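\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\title{The mass and the cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction}

A mass formula computes the covolume of an arithmetic group $\Gamma$. By
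Harder's Gauss--Bonnet theorem [H], it also computes the orbifold Euler
characteristic $\chi(\Gamma)\in\Q$. Prasad [P] gave such a formula for all
semisimple groups, and Belolipetsky and Gan [BG] made it explicit for unimodular
lattices of every signature. Its best known general consequence is the
finiteness theorem of Borel and Prasad [BP]: only finitely many groups of
absolute rank at least $2$ have $|\chi(\Gamma)|$ non-zero and bounded, even when
the algebraic group and the number field vary.
\vskip 5pt

The cohomology of $\Gamma$, however, is measured by the ordinary Euler
characteristic
\[ e(\Gamma)=\sum_i(-1)^i\dim H^i(\Gamma,\Q). \]
This differs from $\chi(\Gamma)$ by a sum over the conjugacy classes of torsion
elements. The sum has been evaluated in various cases (see [GP], [Ho], [Ch]), and
it can swamp the mass. For instance, the masses tabulated in [BG] go down to about
$10^{-14}$, while $e(\Gamma)$ is an integer. One may therefore ask how often the
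mass formula gives the true value of $e(\Gamma)$ to first order.
\vskip 5pt

We shall prove that it does so {\em in all but finitely many commensurability
classes}. More precisely,
\[ e(\Gamma_i)/\chi(\Gamma_i)\longrightarrow 1 \]
for every sequence of pairwise non-commensurable irreducible arithmetic lattices
with $\chi(\Gamma_i)\neq0$ in connected centre-free semisimple Lie groups. The Lie
group and the field may vary, and the lattices need be neither cocompact nor
congruence. For absolute rank $\ell\to\infty$, over a field of degree $d$ and
discriminant $D$, the relative error is at most
\[ (\ell^{d}D)^{-(1-o(1))\ell}, \]
and unimodular lattices show that the constant $1$ in the exponent is optimal.
It follows that the Borel--Prasad theorem holds for cohomology: in all these Lie
groups together, only finitely many commensurability classes contain such a
lattice with total Betti number below a given bound.
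\vskip 5pt

Some cases were known. For Fuchsian groups, the finiteness statement goes back to
Long, Maclachlan and Reid [LMR]. The analogue for definite groups compares the
class number with the mass; for unimodular lattices see Bannai [Ba] and the recent
preprint [CN]. In a fixed Lie group the question is close to that of
Benjamini--Schramm convergence, for which see [ABB] and the work of Fr\k{a}czyk,
Hurtado and Raimbault [FHR]. What has to be added is uniformity in the Lie
group, whose simple factors may grow both in size and in number.
\vskip 5pt

The proof writes each torsion term as a product of local densities, following
Siegel and Borovoi--Rudnick [BR]. In large rank we estimate these densities by
Bruhat--Tits theory and B\'ezout's theorem. In bounded rank and large degree we
do not estimate them at all. Instead, in the spirit of Kottwitz [K], we move them
to an inner form which is compact at nearly all real places, where the method of
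[FHR] applies. The results are Theorems \ref{T:main}, \ref{T:finite} and
\ref{T:uni}.

\section{\bf Basic Notions}

Let $F$ be a number field of degree $d$ and absolute discriminant $D$. For a
finite place $v$, let $q_v$ be the order of the residue field. Let $G$ be an
absolutely simple adjoint group over $F$, with root system $\Phi$ of rank $\ell$,
Weyl group $W$ and Lie algebra $\fg$. Let $\tG\to G$ be the simply connected
cover, $Z$ its kernel, and $G_\infty=G(F\otimes\R)$.
\vskip 5pt

\noindent{\bf Definitions:} The pair $(F,G)$ is {\em admissible} if $G_\infty$ is
non-compact and has a compact Cartan subgroup; $F$ is then totally real. An
{\em arithmetic lattice} of $(F,G)$ is an arithmetic subgroup of $G(F)$ contained
in the identity component $G_\infty^0$.
\vskip 5pt

By [BP, 1.2] and [H], these are exactly the irreducible arithmetic lattices with
$\chi\ne0$ in connected centre-free semisimple Lie groups without compact
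factors. The lattices of one pair are commensurable. All pairs below are
admissible.
\vskip 5pt

For a finite-dimensional complex representation $V$ of $\Gamma$, put
$e(\Gamma,V)=\sum(-1)^i\dim H^i(\Gamma,V)$. By [Bro] (see also [Ho]),
\[ e(\Gamma,V)=\sum_{[\gamma]}\chi(\Gamma_\gamma)\,\mathrm{tr}(\gamma^{-1}|V), \]
where $[\gamma]$ runs over the conjugacy classes of finite order and
$\Gamma_\gamma$ is the centralizer. Hence
\begin{equation}\label{E:wall}
\left|\frac{e(\Gamma,V)}{\chi(\Gamma)\dim V}-1\right|\le
t(\Gamma):=\sum_{[\gamma]\ne1}\frac{|\chi(\Gamma_\gamma)|}{|\chi(\Gamma)|}.
\end{equation}
More generally, the {\em weight} of a $\Gamma$-set is the sum of
$|\chi(\Gamma_x)|/|\chi(\Gamma)|$ over its orbits. The weight does not change if
$\Gamma$ is replaced by a subgroup of finite index or by a finite central
extension.
\vskip 5pt

Every $\Gamma$ lies in a group $\Gamma_K=G(F)\cap K$, where $K=\prod K_v$ is open
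in $G(\A_f)$ and each $K_v$ is a maximal compact subgroup. Let $S$ be the finite
set of places where $K_v$ is not hyperspecial, and put $N_S=\prod_{v\in S}q_v$.
Call $\gamma\in G(F)$ {\em elliptic} if it is non-trivial, has finite order and
lies in $G_\infty^0$. For an element of finite order, the last condition says that
its centralizer contains a compact Cartan subgroup of $G_\infty$. Let $t(K)$ be
the weight of the set of elliptic elements of $\Gamma_K$. Then
\[ t(\Gamma)\le t(K), \]
and our task is to bound $t(K)$.
\vskip 5pt

We use the measures of [Gr] and [BG]. A connected reductive $F$-group $H$ has an
invariant top form $\omega_H$ coming from its Chevalley model. Its square is
defined over $F$, so it gives local measures $|\omega_H|_v$, from which the
Tamagawa measure may be built. The compact real form has volume
\[ \gamma_H=\prod_i(2\pi)^{a_i+1}/a_i!, \]
where the $a_i$ are the exponents of $H$. Put $\mu_{cpt}=|\omega_H|/\gamma_H$ at
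each real place. If $H(F_v)$ has a compact maximal torus $T$, let $c_v(H)$ be the
index of $N_{H(F_v)}(T)/T(F_v)$ in the Weyl group of $H$; otherwise put $c_v(H)=0$.
When all $c_v(H)$ are non-zero, the Gauss--Bonnet theorem ([H], [Se, \S3]) gives,
for arithmetic $\Lambda\subset H(F)$,
\begin{equation}\label{E:GB}
|\chi(\Lambda)|=\mu_{cpt}(\Lambda\backslash H_\infty)\prod_{v|\infty}c_v(H).
\end{equation}

\section{\bf A Mass Formula for Torsion Classes}

Let $\gamma$ be elliptic. Let $H$ be the identity component of its centralizer
in $\tG$, with root system $\Phi_H$, and let $X\subset G$ be its geometric
conjugacy class. Put
\[ \tX=\tG/H,\qquad N=\dim X=\#(\Phi\smallsetminus\Phi_H). \]
The map $\pi:\tX\to X$ is finite \'etale of degree at most $\#Z$, and
$\fo=\pi(\tX(F))$ is the {\em stable class} of $\gamma$. If
$\fm=(\Ad\gamma-1)\fg$, then $\fm+[\fm,\fm]$ is an ideal. So $\fm$ generates
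$\fg$, the set $\Phi\smallsetminus\Phi_H$ spans the root space, and
\[ N\ge2\ell. \]

The form $\omega_{\tG}/\omega_H$ is dual to the wedge of the Chevalley root vectors
in $\fm$. It defines measures $m_v$ on $\tX(F_v)$ and on $X(F_v)$. Let $\rho$ be the
Galois representation on $X^*(H)\otimes\Q$. Every complex conjugation acts by $-1$
on $\rho$ and on the algebraic fundamental group $\pi_1(H)$. Thus the group of
coinvariants $C(H)=\pi_1(H)_{\mathrm{Gal}}$ is killed by $2$ and has order at most
$2^\ell$. Put
\[ m_f=L(1,\rho)\prod_{v<\infty}L_v(1,\rho)^{-1}m_v,\qquad
B_v=\{y\in\tX(F_v):\pi(y)\in K_v\}, \]
and $B=\prod B_v$. We define the {\em mass} of the stable class by
\[ M(\fo,K)=D^{-N/2}(\gamma_G/\gamma_H)^d\,m_f(B). \]

To an orbit $\cO=\cO_\infty\times\cO_f$ of $\tG(\A)$ in $\tX(\A)$ we attach two
quantities. The first is $w(\cO_\infty)=\prod_{v|\infty}c_v(H_{y_v})/c_v(\tG)$,
where $(y_v)\in\cO_\infty$ and $H_y$ is the stabilizer of $y$. The second is the
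Kottwitz invariant $\kappa(\cO)\in C(H)$, the sum of the images of the local
orbits under the maps $H^1(F_v,H)\to C(H)$.

\begin{Prop}\label{P:mass}
Let $t_\fo$ be the weight of the set of elliptic elements of $\Gamma_K\cap\fo$,
and let
\[ \tilde t_\fo=\#C(H)\,D^{-N/2}(\gamma_G/\gamma_H)^d
\sum_{\kappa(\cO)=0}w(\cO_\infty)\,m_f(B\cap\cO_f). \]
Then $t_\fo\le\tilde t_\fo\le\#Z\cdot t_\fo$, and
$\tilde t_\fo\le2^\ell M(\fo,K)$.
\end{Prop}

\begin{proof}
Let $\widetilde\Gamma$ be the inverse image of $\Gamma_K$ in $\tG(F)$. We use two
results of [BR, \S\S3--4], applied after restriction of scalars to $\Q$. An orbit
$\cO$ has a rational point if and only if $\kappa(\cO)=0$. In that case,
\[ \sum_y\frac{|\omega_H|(\widetilde\Gamma_y\backslash H_{y,\infty})}
{|\omega_{\tG}|(\widetilde\Gamma\backslash\tG_\infty)}
=\#C(H)\,D^{-N/2}\,m_f(B\cap\cO_f), \]
where $y$ runs over the rational points of $\cO_\infty\times(B\cap\cO_f)$ modulo
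$\widetilde\Gamma$. By \eqref{E:GB}, $\tilde t_\fo$ is therefore the weight of the
set of $y\in\tX(F)\cap B$ with $\pi(y)$ elliptic. This set maps onto the elliptic
elements of $\Gamma_K\cap\fo$, with fibres of size at most $\#Z$. This gives the
first two inequalities.

For the third, it suffices to show at each real place that
$\sum c_v(H_y)=c_v(\tG)$, summed over the orbits in $\tX(F_v)$. Fix a compact
maximal torus $T$ of $H$ over $F_v$. It has $\#W/\#W_H$ fixed points on $\tX$, and
they are all real because complex conjugation acts trivially on $W$. They lie in
the orbits with $c_v(H_y)\neq0$. Since compact maximal tori of $H_y(F_v)$ are
conjugate, such an orbit contains $\#W_\R(\tG)/\#W_\R(H_y)$ of them, where $W_\R$
denotes the real Weyl group. Summing over the orbits gives the identity.
\end{proof}

We must also count the stable classes in $X$. If $Z\cong\mu_z$, put $E=F$.
Otherwise $Z$ is the kernel of the norm $R_{E/F}\mu_z\to\mu_z$, where $E$ is a
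quadratic field extension, or a cubic \'etale algebra in type $D_\ell$ with $\ell$
even. Let $\fd$ be the discriminant of $E/F$; it is supported in $S$. Consider
the maps
\[ G(F)\xrightarrow{\ \partial\ }H^1(F,Z)\longrightarrow E^\times/E^{\times z} \]
and their local analogues. Taking valuations at the places above $v$ gives a
homomorphism from $K_v$ to a power of $\Z/z$. Let $\xi_v\le(\#Z)^3$ be the order
of its image. For $v\notin S$ the classes are represented by units, so $\xi_v=1$.

\begin{Lem}\label{L:count}
The class $\partial\gamma$ depends only on $\fo$, and at most $\#Z$ stable classes
have given $X$ and $\partial\gamma$. For $\epsilon>0$, the number of stable classes
in $X$ which meet $\Gamma_K$ is at most
\[ C_\epsilon^d\,(\#Z)^{3d+2}\,\big(D^{[E:F]}\,\mathbb{N}\fd\big)^{1/2+\epsilon}
\prod_{v\in S}\xi_v . \]
\end{Lem}

\begin{proof}
A lift $\tilde\gamma\in\tG(\overline F)$ satisfies
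$\sigma(\tilde\gamma)=u_\sigma\tilde\gamma$, where $u$ represents $\partial\gamma$.
Its centralizer is connected [St], hence equal to $H$. So $g\tilde\gamma g^{-1}$
satisfies the same relation if and only if $gH\in\tX(F)$. The lifts of elements of
$X$ form at most $\#Z$ geometric classes, and the first two claims follow.

The kernel of $H^1(F,Z)\to E^\times/E^{\times z}$ has order at most $z$. At most
$z^{3d}h_E$ elements of $E^\times/E^{\times z}$ have all valuations divisible by
$z$. Finally, Minkowski's bound gives $h_E\le C_\epsilon^dD_E^{1/2+\epsilon}$ for the
class number.
\end{proof}

\section{\bf Local Densities}

Fix a finite place $v$ above $p$, and write $q=q_v$. Degrees of subvarieties of
$G$ are taken in the embedding $\Ad:G\to\mathrm{End}(\fg)$. Our first estimate is
crude but has no hypothesis on $p$. The use of the degree to bound a $p$-adic
volume goes back to Oesterl\'e [O].

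\begin{Lem}\label{L:crude}
Let $\gamma\in G(F_v)$ have finite order, and let $\eta$ be a power of $\gamma$
(possibly $1$). Let $Y$ be the class of $\gamma$ under the connected centralizer
of $\eta$, and $N'=\dim Y$. Put $\Delta=\prod(\alpha(\gamma)-1)$, over the roots
with $\alpha(\eta)=1\ne\alpha(\gamma)$. If $m_v$ is defined on $Y$ by the
corresponding root vectors, then
\[ m_v(Y\cap K_v)\le4\deg(Y)\,\big|6^{N'}\cdot\#Z\cdot\Delta\big|_v^{-1}. \]
\end{Lem}

\begin{proof}
Over the integers $A'$ of some finite extension of $F_v$, there is a Chevalley
model $\cG$ of $G$ with $K_v\subset\cG(A')$ [La, Lemma 2.4]. Let $\Lambda$ be its
Lie algebra. The endomorphisms of $\fg(F_v)$ preserving $\Lambda$ form a lattice
$\mathcal L$ containing $\Ad K_v$. Let $\mu$ be the measure on $Y(F_v)$ for which
the intersection of each tangent space with $\mathcal L$ has volume $1$.

Choose a Haar-random linear map $f$ from $\mathcal L$ to the standard lattice in
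$F_v^{N'}$. At each point of $Y$ its Jacobian is a unit with probability at least
$\prod_j(1-q^{-j})>1/4$. Each fibre of $f|_Y$ has at most $\deg Y$ isolated points.
Integrating the Jacobian gives $\mu(Y\cap\mathcal L)\le4\deg Y$.

Now let $\delta\in Y\cap K_v$. The tangent space at $\delta$ consists of the
$\mathrm{ad}(x)\Ad\delta$, with $x$ in the sum $\fm'$ of the $N'$ relevant root
spaces. The orbit map has differential $1-\Ad\delta$ on $\fm'$, of determinant
$\pm\Delta$. The reduction of $\Lambda$ has trivial centre, so
$\mathrm{ad}(x)\Ad\delta\in\mathcal L$ forces $x\in\Lambda$. It remains to bound the
top form $\omega$ of $\fm'$ on vectors $x_i\in\fm'\cap\Lambda$.

The normalized invariant bilinear form is integral on the simply connected
Chevalley lattice, which has index $\#Z$ in the adjoint one. It pairs opposite
root vectors to $\pm1$, $\pm2$ or $\pm3$. So $(\#Z)^2\det\langle x_i,x_j\rangle$ is
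integral, and hence so is $6^{N'}(\#Z)^2\omega(x_1,\dots,x_{N'})^2$.
\end{proof}

For the rest of this section, assume that $p\nmid30\cdot\#Z$. In the building over
the maximal unramified extension of $F_v$, some facet is stable under $K_v$ and
Frobenius. Let $x$ be the barycentre of an orbit of its vertices. By maximality,
$K_v$ is the stabilizer of $x$. The size of the orbit divides $6\cdot\#Z$, and each
vertex becomes hyperspecial after an extension whose ramification index divides a
power of $30$. Hence there is a {\em tame} Galois extension $F'/F_v$, with integers
$A'$, over which $G$ splits and $x$ is hyperspecial. If $\cG$ is the corresponding
model, then
\[ K_v=\cG(A')^{\mathrm{Gal}(F'/F_v)}. \]
A generator of inertia acts on the special fibre $\overline G$ by an automorphism
$\theta$ of order prime to $p$. If $\theta=1$, then $\cG$ descends to a reductive
model. So $\theta\ne1$ for $v\in S$, and we take $\theta=1$ for $v\notin S$. The
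order of $\theta$ modulo inner automorphisms is $1+\ord_v\fd$.

\begin{Lem}\label{L:tame}
Let $\eta\in K_v$ be non-trivial of order prime to $p$. Let $X$ be its class, and
$\overline X$ the class of its reduction. For a component $\overline Y$ of the
fixed locus $\overline X{}^\theta$, let $\delta(\overline Y)$ be its codimension in
$\overline X$. Then
\[ m_v(X\cap K_v)\le\Big(\frac{q+1}{q-1}\Big)^{\ell}\,
\sum_{\overline Y}q^{-\delta(\overline Y)/2}. \]
If $v\in S$, then $\delta(\overline Y)\ge\max(1,\,2\ord_v\fd)$ for every
$\overline Y$.
\end{Lem}

\begin{proof}
As the order of $\eta$ is prime to $p$, the closure $\mathcal X$ of $X$ in $\cG$ is
smooth, with special fibre $\overline X$. The Galois-fixed points of
$\mathcal X(A')$ form the set $X\cap K_v$, and they reduce into
$\overline X{}^\theta(\Fq)$. Let $\varpi$ be a uniformizer of $A'$. By Hensel's lemma
and tameness, the fibre of reduction through a point $y$ has the same measure as
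the lattice of Galois invariants in $\varpi T_y\mathcal X$.

Let $j$ be the ramification index, and diagonalize inertia on $T_y\mathcal X$. Each
eigenvector contributes a factor $q^{-a/j}$ with $1\le a\le j$ to this measure.
Here $a=j$ for the eigenvalue $1$. The other values of $a$ are symmetric under
$a\mapsto j-a$, because the invariant bilinear form is perfect on
$T_y\mathcal X$. So the fibre has measure
$q^{-\dim\overline Y-\delta(\overline Y)/2}$.

Comparing tangent spaces shows that $\overline Y$ is an orbit of
$(\overline G{}^\theta)^0$, and its stabilizers are reductive. A connected reductive
group $J$ over $\Fq$ of rank at most $\ell$ satisfies
$(1-1/q)^\ell\le q^{-\dim J}\#J(\Fq)\le(1+1/q)^\ell$. Lang's theorem now gives the
first assertion.
\vskip 5pt

For the second, take a point of $\overline Y$, with connected centralizer
$\overline H$ and tangent space $\overline\fm$. Then $\delta=\delta(\overline Y)$ is
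the codimension of $\overline\fm{}^\theta$ in $\overline\fm$. Since $\overline\fm$
generates the Lie algebra and $\theta\neq 1$, we have $\delta\ge1$. By [St], $\theta$
preserves a maximal torus of $\overline H$, and so induces an automorphism
$\varphi$ of $\Phi$. Clearly
\begin{equation}\label{E:orbits}
\delta\ge\sum_{\Omega}(\#\Omega-1),
\end{equation}
where $\Omega$ runs over the orbits of $\varphi$ on $\Phi\smallsetminus\Phi_H$.
This set is symmetric and spans the root space. If the right side of
\eqref{E:orbits} is at most $1$, then $\varphi$ is trivial or a root reflection, so
$\theta$ is inner. If the order of $\varphi$ is divisible by $3$, then so is the size
of some $\Omega$, and $\Omega\cup-\Omega$ contributes at least $4$.
\end{proof}

Finally, let $\gamma$ be elliptic and let $\eta$ be its prime-to-$p$ part. Write
$N_p$ for the number of roots for which $\alpha(\gamma)\neq1$ has $p$-power order.
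If $N_p=0$, then $\gamma$ and $\eta$ have the same $H$ and $\tX$, and $B_v$ can only
grow when $\gamma$ is replaced by $\eta$. Suppose in addition that $v\notin S$ and
$B_v\neq\emptyset$. Then $\rho$ is unramified at $v$, and $B_v$ lies in the integral
points of a smooth model of $\tX$, whose special fibre is homogeneous with
connected reductive stabilizer. The order formula for finite reductive groups
gives
\begin{equation}\label{E:good}
L_v(1,\rho)^{-1}m_v(B_v)\le\Big(\frac{q^2+1}{q^2-1}\Big)^{\ell}.
\end{equation}
The product of these bounds over all $v$ is at most $C^{\ell d}$, with $C$ absolute.

\section{\bf Groups of Large Rank}

In this section $\ell$ is large, and $c,C$ denote positive absolute constants.
The group is then classical; let $n$ be the dimension of its standard
representation. For a semisimple element, let $k$ be the codimension of the
largest eigenspace of a lift to $GL_n$, $Sp_n$ or $O_n$. The dimension $N$ of its
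class satisfies
\begin{equation}\label{E:Nk}
k(n-2)/2\le N\le2kn .
\end{equation}
The lower bound can be replaced by $kn/2$ for $GL_n$ and $Sp_n$, and these bounds
hold for all $n$. The degree of $\pi$ is at most $4k$: in type $A$ it is the order
of a group acting freely on the distinct eigenvalues.

\begin{Lem}\label{L:degree}
The class $Y$ of Lemma \ref{L:crude} has degree at most $C^{\dim Y}$. The same holds
for a semisimple class in odd characteristic.
\end{Lem}

\begin{proof}
The class $Y$ is the image of a product of classes in groups $GL_{n_i}$, $Sp_{n_i}$,
$SO_{n_i}$. Ignore the factors which are points. By \eqref{E:Nk}, the others satisfy
$\sum k_in_i\le6\dim Y$.

In one factor, let $\lambda$ be an eigenvalue of largest multiplicity, and let $U$ be
the diagonal matrix of the other $k_i$ eigenvalues. The $GL_{n_i}$-class consists of
the matrices $\lambda+PP'$, where $P$ is $n_i\times k_i$, $P'$ is $k_i\times n_i$ and
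$P'P=U-\lambda$. The inverse of such a matrix is $\lambda^{-1}(1-PU^{-1}P')$, which is
also quadratic in $(P,P')$. Preserving a bilinear form is a condition of degree $4$,
and cuts out a single class of the full isometry group.

So $Y$ is a component of the image, under a map of degree at most $4$, of a variety
defined by equations of degree at most $4$ in at most $12\dim Y$ variables. Now apply
B\'ezout's inequality.
\end{proof}

For $\theta\ne1$ as in \S4, put $b=n$ if $\theta$ is outer of type $A$. Otherwise
$\theta$ is induced by a matrix, and we let $b$ be the codimension of its largest
eigenspace.

\begin{Lem}\label{L:comp}
In Lemma \ref{L:tame}, let $v\in S$ and let $k$ be attached to $\eta$. Then
$\overline X{}^\theta$ has at most $C^{kb}$ components, and each has
$\delta\ge ckb$. Moreover $\xi_v\le C^b$.
\end{Lem}

\begin{proof}
Let $y\in\overline X{}^\theta$. Suppose first that $y$ and $\theta$ lift to commuting
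matrices, with joint eigenvalues $(y_i,\theta_i)$. Let $\delta'$ be the number of pairs
$(i,j)$ with $y_i\ne y_j$ and $\theta_i\ne\theta_j$. Group the eigenspaces of $y$ into
two blocks, the smaller of dimension $k'\ge k/3$. Do the same for $\theta$, with
$b'\ge b/3$. If the two smaller blocks meet in dimension $a$, then
\[ \delta'/2\ge a(n-k'-b'+a)+(k'-a)(b'-a)\ge k'b'/4 . \]
Indeed, the second term suffices when $a\le\min(k',b')/2$, and the first one
otherwise. In type $A$ we have $\delta=\delta'$. In the other types the Lie algebra
is a symmetric or exterior square, and $\delta\ge\delta'/2-\min(k,b)$. Together with
$\delta\ge1$, this gives $\delta\ge ckb$.

Suppose next that there are no commuting lifts. We claim that $\varphi$ fixes at
most $2k$ roots outside $\Phi_H$. If $\theta$ multiplies a lift of $y$ by a scalar
$\ne1$, then $k\ge n/2$ and $\varphi$ fixes no weight of the standard representation,
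so it fixes at most $n$ roots. If $\theta$ is outer of type $A$, then
$\varphi(\varepsilon_i)=-\varepsilon_{\tau(i)}$ for a permutation $\tau$. A fixed root
has the form $\varepsilon_i-\varepsilon_{\tau(i)}$, and at most $2k$ of these lie outside
$\Phi_H$. This proves the claim, and \eqref{E:orbits} gives
$\delta\ge(N-2k)/2\ge ckn\geq ckb$.
\vskip 5pt

The fixed locus is a linear section of $\overline X$. So it has at most
$\deg\overline X\le C^{kn}$ components, which suffices if $b\ge n/2$. If $b<n/2$, the
lifts always commute. The orbit of $y$ under the centralizer of $\theta$ in $GL_n$,
$Sp_n$ or $O_n$ is then determined by distributing $k$ eigenvalues among at most $b+1$
eigenspaces. This gives at most $4(b+1)^k$ components.

The bound on $\xi_v$ is clear unless the type is $A$ and $b<n/2$. In that case
$G=PGL_n$ over an unramified extension, where $\partial$ is the determinant. The
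point $x$ is a norm whose jumps in $\R/\Z$ have the same multiplicities as the
eigenvalues of $\theta$. An element $g\in K_v$ translates the jumps by
$\pm\ord(\det g)/n$. One jump has multiplicity greater than $n/2$, so $n$ divides
$\ord(\det g)$ and $\xi_v=1$.
\end{proof}

\begin{Lem}\label{L:arch}
$\gamma_G/\gamma_H\le(C/n)^{N/2}$.
\end{Lem}

\begin{proof}
The product of the factorials of the exponents is the product of the heights of
the positive roots. For any positive system of $\Phi$, the height of a root in
$\Phi_H$ is at most its height in $\Phi$. So
\[ \gamma_G/\gamma_H\le(2\pi)^{N/2}\prod_{\alpha\notin\Phi_H}|\mathrm{ht}(\alpha)|^{-1/2}. \]
Take the geometric mean over all positive systems. The average of
$\log|\mathrm{ht}|$ over a $W$-orbit of roots is at least $\log n-C$.
\end{proof}

\begin{Prop}\label{P:rank}
As $\ell\to\infty$, we have $t(K)\le(\ell^dD)^{-(1-o(1))\ell}$, uniformly in $F$, $G$
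and $K$.
\end{Prop}

\begin{proof}
Fix $N\ge2\ell$ and put $\mathcal N=(n^dD)^N$. Call a factor {\em negligible} if it is
at most $\mathcal N^{o(1)}$, uniformly as $n\to\infty$. It suffices to show that the
classes of dimension $N$ contribute at most $\mathcal N^{-1/2+o(1)}$.

An elliptic class is determined, up to two choices, by $k+1$ roots of unity of
degree at most $2N^2d$ over $\Q$. So the number of classes $X$ is
$\exp O(\frac Nn\log nd)$, which is negligible. Fix $X$. We apply Proposition
\ref{P:mass} and Lemma \ref{L:count}, with a small fixed $\epsilon$. By Lemma
\ref{L:arch}, $D^{-N/2}(\gamma_G/\gamma_H)^d$ is at most $\mathcal N^{-1/2}$ times a
negligible factor. We show that the product of all the other factors is at most
$\mathcal N^{C\epsilon+o(1)}$.
\vskip 5pt

{\em Exceptional primes.} Let $p_0\geq 5$ be an absolute constant, chosen below. Call
$p$ exceptional if $p\le p_0$, or $p\mid\#Z$, or $N_p>0$. Let $Q$ be the product of
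these primes and $R$ the set of places above them. Note that $\sum_pN_p\le N$.

If $N_p>0$, then $[F(\zeta_p):F]\le N_p$. If moreover $p-1>N_p$, every place of $F$
above $p$ is ramified over $\Q$, so $\ord_pD\ge d/2$. There are at most $\sqrt{2N}$
primes with $p-1\le N_p$. Hence
\begin{equation}\label{E:Q}
Q^d\le D^2\,n^{Cd\sqrt N}.
\end{equation}
It follows that $Q^{Cd}$ and $n^{C\#R}$ are negligible. Since $k\le C\sqrt N$, we also
have $Q^{kd}\le\mathcal N^{C}$. In particular, Lemma \ref{L:count} contributes a
negligible factor times
\[ \prod_{v\in S\smallsetminus R}\xi_v\,q_v^{(1/2+\epsilon)\ord_v\fd}. \]

{\em The $L$-value.} Put $\rho'=\rho\oplus\chi_{E/F}$ in type $A$, where $E/F$ is a CM
extension, and $\rho'=\rho$ otherwise. In the usual coordinates, $\rho'$ is the
orthogonal complement of $\Phi_H$. It is spanned by at most $k+1$ signed sums of
coordinate vectors with disjoint supports, which the Galois group permutes up to
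sign. So $\rho'$ is a sum of representations induced from quadratic characters,
and these are non-trivial since complex conjugation acts by $-1$.

It is also a summand of a permutation representation of degree at most $4k$,
unramified outside $S\cup R$. The usual bound for the different shows that its
conductor has norm at most $C^{k^2d}\prod_{S\cup R}q_v^{4k}$; the first factor accounts
for wild ramification at the primes $p\le4k$. By the convexity bound [R],
\[ L(1,\rho')\le C_\epsilon^{kd}\Big(D^{2k}\,C^{k^2d}\prod_{v\in S\cup R}q_v^{4k}\Big)^{\epsilon}
\le\mathcal N^{C\epsilon+o(1)}\prod_{v\in S\smallsetminus R}q_v^{4\epsilon k}. \]
In type $A$, the relative class number formula gives
$L(1,\chi_{E/F})^{-1}\le C^d(D\,\mathbb N\fd)^{1/2}$.
\vskip 5pt

{\em Places outside $R$.} Those outside $S$ are negligible by \eqref{E:good}. Let
$v\in S\smallsetminus R$. Here $N_p=0$, so we may replace $\gamma$ by its prime-to-$p$
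part. By \eqref{E:Nk}, this changes $k$ by at most a bounded factor. Let
$\delta_v\ge ckb$ be the least codimension in Lemma \ref{L:tame}. We have
$\ord_v\fd\le\delta_v/2$ in general, and $\ord_v\fd\le C\delta_v/n$ in type $A$.
Multiply $L_v(1,\rho)^{-1}m_v(B_v)$ by the factors at $v$ found above. By Lemmas
\ref{L:tame} and \ref{L:comp}, the result is at most
\[ \exp(4\ell/q_v)\,C^{kb}\,q_v^{-\delta_v/6+4\epsilon k}\le\exp(4\ell/q_v-4), \]
for all small $\epsilon$, provided that $p_0$ is large. Only the places with
$q_v\le\ell$ give a factor above $1$, and over them $\sum1/q_v\le Cd\log\log\ell$. So
the product is negligible.
\vskip 5pt

{\em Places in $R$.} The product of $\exp(4\ell/q_v)$ over $R$ is negligible for the
same reason. It absorbs the factors $L_v(1,\rho)^{-1}$ and
$((q_v+1)/(q_v-1))^\ell$.

There are $o(\log n)$ primes with $p\le p_0$ or $p\mid\#Z$. For these, use Lemma
\ref{L:crude} with $\eta=1$, and Lemma \ref{L:degree}. Here $\Delta$ is an integer of
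$F$ with conjugates at most $2^N$ in size. So $\prod_{v|p}m_v(B_v)\le C^{Nd}$, and the
total is negligible.

For each remaining exceptional $p$, taking prime-to-$p$ parts fibres $X$ over a class
$X'$, and maps $X\cap K_v$ into $X'\cap K_v$. For large $p_0$, Lemmas \ref{L:tame} and
\ref{L:comp} give $m_v(X'\cap K_v)\le((q_v+1)/(q_v-1))^\ell$; this is trivial if
$X'=\{1\}$. Each fibre is a union of at most $\#Z$ classes $Y$ of dimension $N_p$. By
Lemmas \ref{L:crude} and \ref{L:degree}, the fibres above $p$ contribute at most
$C^{N_pd}$, apart from a factor $n^C$ at each place. Since $\sum N_p\le N$, the total
is again negligible.

As $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{\bf Groups of Bounded Rank}

In this section the root system $\Phi$ is fixed, and constants may depend on it.

\begin{Prop}\label{P:disc}
For fixed $d$, we have $t(K)\to0$ as $DN_S\to\infty$.
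\end{Prop}

\begin{proof}
Elliptic elements have bounded order, so the number of classes $X$ and their degrees
are bounded. By Lemma \ref{L:crude}, the places dividing $30\cdot\#Z$ or one of these
orders contribute a bounded factor. At the other places we use Lemma \ref{L:tame} and
\eqref{E:good}; the number of components $\overline Y$ is bounded by B\'ezout's theorem.

The splitting field of $\rho$ has bounded degree, and its discriminant is at most
$C(DN_S)^C$. By Artin induction and the Brauer--Siegel theorem,
$L(1,\rho)\le C_\epsilon(DN_S)^\epsilon$. We have $N\ge[E:F]+1$, because $E=F$ when
$\ell=1$ and $N\ge4$ otherwise. Also $\delta(\overline Y)\ge\ord_v\fd+1$ for $v\in S$.
Proposition \ref{P:mass} and Lemma \ref{L:count} now give
\[ t(K)\le C_\epsilon\,C^{\#S}(DN_S)^{-1/2+C\epsilon}. \]
Finally, $C^{\#S}\le C_\epsilon N_S^\epsilon$ for fixed $d$.
\end{proof}

When $d$ grows, these estimates lose a factor $C^d$. The discriminant need not make up
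for it, since there are towers of bounded root discriminant. We first treat groups
with few non-compact factors. The argument for this case is that of [FHR].

\begin{Lem}\label{L:gap}
Suppose that $d\ge\ell+2$, and that $G$ is compact at all real places other than
$v_0,\dots,v_\ell$. Then $t(K)\le C\exp(-cd)$.
\end{Lem}

\begin{proof}
The group $\Gamma=\Gamma_K$ is a cocompact lattice in $J=\prod_iG(F_{v_i})$, and there
are finitely many possibilities for $J$. For a point $x$ of the symmetric space of $J$,
let $\Sigma_x$ be the set of elements of $\Gamma$ moving $x$ by at most $\epsilon d$.

Breuillard's height gap theorem [Bre] concerns the normalized height
$\lim_j h(\Sigma^j)/j$ of a finite set $\Sigma\subset GL_m(\overline\Q)$. It states that
if this is below a positive constant depending only on $m$, then $\Sigma$ generates a
virtually solvable group. Now $\Gamma$ is bounded at all places other than the $v_i$.
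So $\Ad\Sigma_x$ has normalized height at most $C\epsilon$, and the theorem applies for
a small fixed $\epsilon$. By the theorems of Mal'cev and Platonov [We, 3.6 and Ch.~10],
$\langle\Sigma_x\rangle$ has a triangularizable subgroup $\Lambda$ of bounded index. As
$G$ is anisotropic, $\Lambda$ is diagonalizable.

The eigenvalues of elements of $\Lambda$ are algebraic units of degree at most $Cd$.
Taking logarithms of their absolute values above $v_0,\dots,v_\ell$ gives a
homomorphism from $\Lambda$ to a real vector space of bounded dimension. Its kernel is
the torsion subgroup, of order at most $d^C$. By Dobrowolski's bound [D], non-zero
vectors in the image have length at least $c/d$. The quotient of two elements of
$\Sigma_x$ in one coset of $\Lambda$ has image of length at most $Cd$. Hence
$\#\Sigma_x\le d^C$.

Now average over $\Gamma\backslash J$ the number of elliptic elements in $\Sigma_x$.
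Unfolding gives
\[ \sum_{[\gamma]}\frac{\mathrm{vol}(\Gamma_\gamma\backslash J_\gamma)}
{\mathrm{vol}(\Gamma\backslash J)}\;
\mathrm{vol}\{g\in J_\gamma\backslash J:\gamma\in\Sigma_{gx}\}\le d^C . \]
The last set contains all $g$ for which $gx$ is within $\epsilon d/2$ of the fixed set
of $\gamma$. This fixed set is a proper totally geodesic subspace, homogeneous under
$J_\gamma$, and there are finitely many conjugacy classes of groups $J_\gamma$. Tubes
around such a subspace grow exponentially, so the volume is at least $c\exp(cd)$. The
lemma follows from \eqref{E:GB}.
\end{proof}

\begin{Prop}\label{P:degree}
For every admissible pair with $d\ge\ell+2$, we have $t(K)\le C\exp(-cd)$.
\end{Prop}

\begin{proof}
Fix real places $v_0,\dots,v_\ell$. Consider the classes in $H^1(F,G)$ which are trivial
at all finite places, give a non-compact form at $v_1$, and give the compact form at
all real places other than the $v_i$. Only one local class gives the compact form. So
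the number of these classes is bounded, by the Hasse principle for adjoint groups
[PR, Theorem 6.22]. For each of them, fix the inner form $G'$, and let $K'$ be the image
of $K$ under an inner identification $G(\A_f)\cong G'(\A_f)$. By Lemma \ref{L:gap}, it
suffices to prove that
\begin{equation}\label{E:transfer}
t(K)\le C\sum_{G'}t(K').
\end{equation}

Let $\gamma\in\Gamma_K$ be elliptic, with stable class $\fo$. By weak approximation, the
connected centralizer of $\gamma$ in $G$ has a maximal $F$-torus $T$ which is compact at
all real places. It contains $\gamma$. Let $\alpha_1,\dots,\alpha_\ell$ be simple roots
of $T$. At a real place we have $H^1(F_v,T)=\mathrm{Hom}(\Z\Phi,\pm1)$. Twisting by a
class $u_v$ exchanges compact and non-compact roots exactly where $u_v(\alpha)=-1$.

For $1\le i\le\ell$, choose $u_{v_i}$ so that $\alpha_i$ becomes non-compact. At the real
places other than $v_0,\dots,v_\ell$, choose $u_v$ so that all roots become compact. At
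the finite places take $u_v=0$. The Tate--Nakayama sequence
\[ H^1(F,T)\longrightarrow\bigoplus_vH^1(F_v,T)\longrightarrow X_*(T)_{\mathrm{Gal}} \]
is exact, and $H^1(F_{v_0},T)=X_*(T)/2X_*(T)$ maps onto the last group. So the $u_v$ for
$v\neq v_0$ come from a global class $u$.

Twisting by $u$ gives one of the groups $G'$, and leaves $T$ and $\gamma$ unchanged. We
obtain an elliptic stable class $\fo'$ in $G'$ with the same geometric class and the
same $\partial\gamma$. By Lemma \ref{L:count}, the map $\fo\mapsto(G',\fo')$ is at most
$\#Z$ to one.

The spaces $\tX$ and $\tX'$ are isomorphic over $\A_f$, and the stabilizers $H$ and $H'$
are inner forms of each other. The resulting identification of $G(\A_f)$ with $G'(\A_f)$
carries $K$ to a conjugate of $K'$. Conjugation does not affect $m_f(B)$, since $G'$ acts
on $\tX'$ preserving the top form. Therefore
\[ M(\fo',K')=M(\fo,K). \]

It remains to show that a fixed proportion of this mass comes from adelic orbits with
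rational points. Let $y\in\tX'(F)$ be the base point, and $s_i$ the reflection in
$\alpha_i$. At $v_i$, the point $s_iy$ is real and fixed by $T$. A computation in
$SU(1,1)$ shows that its orbit is given by the cocycle $\alpha_i^\vee(-1)$. Its local
Kottwitz invariant is thus the image of $\alpha_i^\vee$ in $C(H')$. The simple coroots
generate $C(H')$, and this group is killed by $2$.

So, given any $\cO_f$, we can achieve $\kappa(\cO_\infty\times\cO_f)=0$ by taking $y$ or
$s_iy$ at each $v_i$ with $i\ge1$, and $y$ at the other real places. The compact places
contribute $1$ to $w(\cO_\infty)$, so $w(\cO_\infty)\ge(\#W)^{-\ell-1}$. Applying
Proposition \ref{P:mass} to $G$ and to $G'$, we find
\[ t_\fo\le2^\ell M(\fo',K')\le2^\ell(\#W)^{\ell+1}\,\#Z\cdot t_{\fo'}. \]
Summing over $\fo$ gives \eqref{E:transfer}.
\end{proof}

\section{\bf Euler Characteristics and Unimodular Lattices}

We can now put the three ranges together.

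\begin{Thm}\label{T:main}
Let $\epsilon>0$. For all but finitely many admissible pairs $(F,G)$, every arithmetic
lattice $\Gamma$ of $(F,G)$ and every non-zero finite-dimensional complex
representation $V$ of $\Gamma$ satisfy
\[ \left|\frac{e(\Gamma,V)}{\chi(\Gamma)\dim V}-1\right|\le\epsilon . \]
As $\ell\to\infty$, the left side is at most $(\ell^dD)^{-(1-o(1))\ell}$, uniformly in
all the data. For a fixed root system it is exponentially small in $d$.
\end{Thm}

\begin{proof}
The two rates follow from \eqref{E:wall} and Propositions \ref{P:rank} and
\ref{P:degree}. Suppose that $t(K)>\epsilon$. These propositions bound first $\ell$ and
then $d$, and Proposition \ref{P:disc} bounds $DN_S$. This leaves finitely many $F$ and
$S$. For each of them, only finitely many groups of a given type are unramified outside
$S$, by Hermite's theorem and the Hasse principle.
\end{proof}

\begin{Thm}\label{T:finite}
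Let $A>0$. Consider all irreducible arithmetic lattices $\Gamma$ with $\chi(\Gamma)\ne0$,
in all connected centre-free semisimple Lie groups without compact factors. Those with
$|e(\Gamma)|\le A$ lie in finitely many commensurability classes. In particular, so do
those with $\dim H^*(\Gamma,\Q)\le A$.
\end{Thm}

\begin{proof}
By Theorem \ref{T:main}, we may assume that $|\chi(\Gamma)|\le2A$. By \eqref{E:GB}, the
covolume of $\Gamma_K$ for $\mu_{cpt}$ is then bounded. For $\ell\ge2$ this leaves finitely
many pairs $(F,G)$, by [BP, Theorem A]. For $\ell=1$, Borel [Bo] proves the same in each
fixed Lie group, so it suffices to bound $d$.

Here $G$ comes from a quaternion algebra. Ramify it at an even number of further real
places, so that one or two split real places remain. This changes neither the Tamagawa
number nor $K$. By strong approximation, the covolume of $\Gamma_K$ is inversely
proportional to the order of
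\[ \A_f^\times\big/F_+^\times\,\A_f^{\times2}\,\mathrm{Nrd}(K), \]
where $F_+^\times$ consists of the elements positive at the ramified real places. So the
covolume does not increase. Borel's theorem for $PGL_2(\R)$ and $PGL_2(\R)^2$ now
bounds $d$.
\end{proof}

We end with the groups of [BG]. Let $L_{r,s}$ be the odd unimodular lattice of signature
$(r,s)$, with $r,s\ge1$. Its mass $Mass(L_{r,s})$, the covolume of $SO(L_{r,s})$ for
$\mu_{cpt}$, is given explicitly in [BG]. Let $\Gamma_{r,s}$ be the subgroup of index $2$
in $SO(L_{r,s})$ lying in the identity component of $SO(r,s)$.

\begin{Thm}\label{T:uni}
Suppose that $rs$ is even, and let $\ell=[(r+s)/2]\to\infty$. Then, uniformly in the
signature,
\[ e(\Gamma_{r,s})=(-1)^{rs/2}\,\nu\binom{\ell}{[s/2]}\,Mass(L_{r,s})\,
\Big(1+O\big(\ell^{-(1-o(1))\ell}\big)\Big), \]
where $\nu=2$ if $r+s$ is odd and $\nu=4$ if $r+s$ is even. In particular,
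\[ \dim H^*(\Gamma_{r,s},\Q)\ge\ell^{(1-o(1))\ell^2}. \]
\end{Thm}

\begin{proof}
For $SO(r,s)$, the constant $c_v$ in \eqref{E:GB} is the binomial coefficient. The sign
of $\chi$ is $(-1)^{rs/2}$, as the symmetric space has dimension $rs$. Passing to
$\Gamma_{r,s}$ doubles $\chi$. When $r+s$ is even, dividing by $\pm1$ doubles it again, and
does not change the rational cohomology. Now apply Theorem \ref{T:main}. The formulas of
[BG] give $\log Mass(L_{r,s})\sim\ell^2\log\ell$.
\end{proof}
\vskip 5pt

\noindent{\bf Remarks:}
(i) The exponent in Proposition \ref{P:rank} cannot be improved. The centralizer of
$\mathrm{diag}(1,-1,\dots,-1)$ in $\Gamma_{2\ell-1,2}$ contains $\Gamma_{2\ell-2,2}$ with
index $2$. By [BG], this class alone contributes
\[ \frac{Mass(L_{2\ell-2,2})}{2\,Mass(L_{2\ell-1,2})}
=\frac{(\ell-1)!}{(2\ell-1)!}\exp O(\ell)=\ell^{-(1+o(1))\ell} \]
to the sum $t(\Gamma_{2\ell-1,2})$ of the torsion terms. This is the sense in which the
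bound of the introduction is optimal.
\vskip 5pt

(ii) Theorem \ref{T:finite} does not hold for conjugacy classes in place of
commensurability classes. The modular group has infinitely many subgroups of finite index
which are generated by torsion, and all of them are rationally acyclic.
\vskip 5pt

(iii) The exceptional sets are not made explicit, and our use of the Brauer--Siegel
theorem is ineffective. Nothing is claimed when $\chi(\Gamma)=0$, which for $L_{r,s}$ is
the case where $r$ and $s$ are both odd.

\begin{thebibliography}{LMR}

\bibitem[ABB]{ABB} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov,
J. Raimbault and I. Samet, {\em On the growth of $L^2$-invariants for sequences of
lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem[Ba]{Ba} Etsuko Bannai, {\em Positive definite unimodular lattices with trivial
automorphism groups}, Mem. Amer. Math. Soc. 429 (1990).

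\bibitem[BG]{BG} M. Belolipetsky and W. T. Gan, {\em The mass of unimodular lattices},
J. Number Theory 114 (2005).

\bibitem[Bo]{Bo} A. Borel, {\em Commensurability classes and volumes of hyperbolic
3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).

\bibitem[BP]{BP} A. Borel and G. Prasad, {\em Finiteness theorems for discrete subgroups
of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES 69 (1989).

\bibitem[BR]{BR} M. Borovoi and Z. Rudnick, {\em Hardy--Littlewood varieties and
semisimple groups}, Invent. Math. 119 (1995).

\bibitem[Bre]{Bre} E. Breuillard, {\em A height gap theorem for finite subsets of
$GL_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011).

\bibitem[Bro]{Bro} K. S. Brown, {\em Complete Euler characteristics and fixed-point
theory}, J. Pure Appl. Algebra 24 (1982).

\bibitem[Ch]{Ch} G. Chenevier, {\em The characteristic masses of Niemeier lattices},
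J. Th\'eor. Nombres Bordeaux 32 (2020).

\bibitem[CN]{CN} {\em Asymptotic class numbers of even unimodular lattices}, preprint,
arXiv:2612.21858.

\bibitem[D]{D} E. Dobrowolski, {\em On a question of Lehmer and the number of irreducible
factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem[FHR]{FHR} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, {\em Benjamini--Schramm
convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem[Gr]{Gr} B. H. Gross, {\em On the motive of a reductive group}, Invent. Math. 130
(1997).

\bibitem[GP]{GP} B. H. Gross and D. Pollack, {\em On the Euler characteristic of the
discrete spectrum}, J. Number Theory 110 (2005).

\bibitem[H]{H} G. Harder, {\em A Gauss--Bonnet formula for discrete arithmetically defined
groups}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).

\bibitem[Ho]{Ho} I. Horozov, {\em Euler characteristics of arithmetic groups}, Math. Res.
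Lett. 12 (2005).

\bibitem[K]{K} R. Kottwitz, {\em Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[La]{La} M. Larsen, {\em Maximality of Galois actions for compatible systems},
Duke Math. J. 80 (1995).

\bibitem[LMR]{LMR} D. Long, C. Maclachlan and A. Reid, {\em Arithmetic Fuchsian groups of
genus zero}, Pure Appl. Math. Q. 2 (2006).

\bibitem[O]{O} J. Oesterl\'e, {\em R\'eduction modulo $p^n$ des sous-ensembles analytiques
ferm\'es de $\Z_p^N$}, Invent. Math. 66 (1982).

\bibitem[P]{P} G. Prasad, {\em Volumes of $S$-arithmetic quotients of semi-simple groups},
Publ. Math. IH\'ES 69 (1989).

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, {\em Algebraic Groups and Number Theory},
Academic Press, 1994.

\bibitem[R]{R} H. Rademacher, {\em On the Phragm\'en--Lindel\"of theorem and some
applications}, Math. Z. 72 (1959).

\bibitem[Se]{Se} J.-P. Serre, {\em Cohomologie des groupes discrets}, Ann. of Math.
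Studies 70, 1971.

\bibitem[St]{St} R. Steinberg, {\em Endomorphisms of linear algebraic groups}, Mem. Amer.
Math. Soc. 80 (1968).

\bibitem[We]{We} B. A. F. Wehrfritz, {\em Infinite Linear Groups}, Springer, 1973.

\end{thebibliography}

\end{document}
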